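\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\FC}{\mathcal{F}C_b^\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}{\langle p\rangle}
\newcommand{\one}{\mathbf{e}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Strong uniqueness and the $\Phi^4_3$ Hamiltonian]
{Strong uniqueness for the Dirichlet operator of the $\Phi^4_3$ vacuum
and identification of the Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
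Essential self-adjointness on smooth cylinder functions is proved for a class
of infinite dimensional Dirichlet operators whose drift need not be known
explicitly. The hypotheses concern only conditional covariances and second
moments. They are verified for the time-zero measure of the $\Phi^4_3$ field
in infinite volume, for every coupling constant and throughout the high
temperature phase. It follows that the Hamiltonian of this theory is, up to
the factor $-\frac12$, the closure of the Dirichlet operator of its vacuum
measure. In particular, the vacuum determines the dynamics.
\end{abstract}

\subjclass[2020]{Primary: 47B25, 81T08; Secondary: 31C25, 60J60, 82B20}
\keywords{Dirichlet operators, essential self-adjointness, Markov uniqueness,
$\Phi^4_3$ model, correlation inequalities, a--priori estimates}

\maketitle

\section{Introduction}

A probability measure $\nu$ on a space of distributions with a square
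integrable logarithmic derivative $\beta$ defines a symmetric operator
$L=\Delta+(\beta,\nabla\,\cdot)$ on the smooth cylinder functions, its
Dirichlet operator. Strong uniqueness means that $L$ is essentially
self-adjoint in $L^2(\nu)$. Markov uniqueness is the weaker property that only
one self-adjoint extension generates a Markov semigroup. In infinite
dimensions even the weaker property can fail, see \cite{Eb}, \cite{AMR}.

Quantum field theory supplies two families of such operators. In stochastic
quantization, $\nu$ is the Euclidean measure. For the $P(\Phi)_2$ model in
finite volume with regularized noise, Markov uniqueness was proved in
\cite{RZ} and strong uniqueness by Liskevich and R\"ockner \cite{LR}. For
space-time white noise, a restricted form of Markov uniqueness was obtained in
\cite{RZZ}. Strong uniqueness for $\Phi^4_2$ is due to Da Prato and Debussche
\cite{DD} on the torus and to Nagoji \cite{Na} on the plane. All these results
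concern two space-time dimensions. The Euclidean $\Phi^4_3$ measure lies
outside this framework \cite{ALZ}, although it carries a Dirichlet form
\cite{ZZ}.

The second family is older, and was one of the original reasons for studying
Dirichlet forms in infinite dimensions. Here $\nu$ is the distribution of the
time-zero field in the vacuum. Coester and Haag \cite{CH} and Araki \cite{Ar}
proposed that this measure should determine the Hamiltonian $H$ through
\begin{equation}\label{araki}
\langle F,HG\rangle=\frac12\int(\nabla F,\nabla G)\,d\nu ,
\end{equation}
a formula in which no counterterm appears. Albeverio and H{\o}egh-Krohn
\cite{AHK} established \eqref{araki} on cylinder functions for models in two
space-time dimensions; see also Herbst \cite{He}. The formula determines $H$
only if the cylinder functions are dense in the physical Hilbert space and
form a domain of uniqueness. Density is a consequence of the global Markov
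property, for which we refer to \cite{AHKZ} in two dimensions. For $\Phi^4_3$
in finite spatial volume, Barashkov and Gunaratnam \cite{BG} recently proved
the Markov property and constructed the Hamiltonian on an $L^2$-space of
boundary fields. We know of no earlier result, in finite or infinite volume,
which shows that the cylinder functions are a core, or even a form core, for
the $\Phi^4_3$ Hamiltonian.

In this paper we solve the problem for the $\Phi^4_3$ field without cutoffs,
for every coupling constant and in the whole high temperature phase
(Theorem~\ref{thm2}). The vacuum measure has a square integrable logarithmic
derivative, its Dirichlet operator is essentially self-adjoint, the physical
Hilbert space is $L^2(\nu)$, and $H=-\frac12\overline L$. We deduce this from
a general criterion for strong uniqueness (Theorem~\ref{thm1}).

As in \cite{LS}, \cite{AKR} and \cite{LR}, the proof rests on gradient
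estimates for approximating equations. The criteria in those papers require
a one-sided bound on the derivative of the drift, up to a perturbation with
values in the tangent space. Here there is no usable formula for the drift,
and the one-sided bound that we can prove diverges logarithmically with the
cutoff. We therefore regularize the measure, by adding a small white noise to
the field. The derivative of the resulting drift is, up to sign, a
deterministic convolution plus a kernel with nonnegative entries. This
structure gives pointwise gradient bounds and coercivity at high frequencies.
It also reduces the error of the approximation to the conditional variance of
a single random variable, which can be estimated from the two-point function.

Adding noise in this way is Eldan's stochastic localization \cite{El},
\cite{CE}, or equivalently a Polchinski flow \cite{BBD}. The idea of
controlling this flow for $\Phi^4$ measures by the Ding--Song--Sun inequality
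\cite{DSS} and the skeleton inequalities \cite{BFS1}, \cite{BFS2} is due to
Bauerschmidt and Dagallier \cite{BD}, who used it to prove a logarithmic
Sobolev inequality. Conditional expectations of the logarithmic derivative
appear in earlier uniqueness criteria, see \cite[Chapter 5]{Eb}.

Section 2 contains the setting and the statements. The a--priori estimates are
derived in Section 3 and the criterion is proved in Section 4. Section 5
treats the $\Phi^4_3$ field, and Section 6 collects some complements and open
questions.

\section{Framework and main results}

Let $\cS=\cS(\R^2)$ be the real Schwartz space, with the $L^2$ inner product
$(\cdot,\cdot)$. We write $\FC$ for the set of functions on $\cS'$ of the form
$$
F(\phi)=\Phi(\phi(h_1),\dots,\phi(h_k)),\qquad h_i\in\cS,\quad
\Phi\in C_b^\infty(\R^k),
$$
and put $\nabla F=\sum_i\partial_i\Phi\,h_i$. A probability measure $\nu$ on
$\cS'$ has a \emph{square integrable logarithmic derivative} if for each
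$h\in\cS$ there is $\beta(h)\in L^2(\nu)$ with
$\int(\nabla F,h)\,d\nu=-\int F\beta(h)\,d\nu$ for all $F\in\FC$. Its
\emph{Dirichlet operator} is then
\begin{equation}\label{L}
LF=\sum_{i,j}(h_i,h_j)\,\partial_i\partial_j\Phi+\sum_i\beta(h_i)\,\partial_i\Phi,
\qquad F\in\FC .
\end{equation}
It satisfies $\int F\,LG\,d\nu=-\int(\nabla F,\nabla G)\,d\nu$.

\subsection*{A criterion for strong uniqueness}
Let $a=a_n\to0$ and $\ell=\ell_n\to\infty$, where $1/a$ and $\ell$ are even
integers, and let $\Sigma=\Sigma_n=(a\Z/\ell\Z)^2$. On $\Sigma$ we write
$\int dx=a^2\sum_x$, and $|x|$ is the distance to the origin. Norms
$\|\cdot\|$, kernels, gradients, Laplacians and Brownian motions on
$\R^\Sigma$ refer to the inner product $(u,v)=\int uv\,dx$. A convolution
operator is identified with its symbol, a function of $p\in(2\pi/\ell)\Z^2$
with $|p_i|\le\pi/a$. We put $\jp=1+|p|$. A function $h\in\cS$ is regarded as
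an element of $\R^\Sigma$ by periodization and restriction, and
$\phi(h)=(\phi,h)$. In this way each $F\in\FC$ becomes a function on
$\R^\Sigma$.

Let $\nu_n$ be a probability measure on $\R^\Sigma$. Let $\phi$ have law
$\nu_n$, let $W$ be an independent Brownian motion in $\R^\Sigma$, and for
$t>0$ put
$$
Y_t=\phi+W_{1/t},\qquad
\Gamma_t(y;x,x')=\Cov\big(\phi(x),\phi(x')\mid Y_t=y\big).
$$
We consider the following conditions, with $C$ independent of $n$ and $t$.

\begin{itemize}
\item[(A1)] $\nu_n$ is even and translation invariant and has moments of all
orders. It has a smooth positive density, whose logarithmic gradient $\beta^n$
grows at most polynomially. We write $\beta^n(h)=(\beta^n,h)$.
\item[(A2)] For all $h\in\R^\Sigma$,
$$\E\,\phi(h)^2\le C(h,\jp^{-1}h),\qquad \E\,\beta^n(h)^2\le C(h,\jp h).$$
\item[(A3)] For each $t>0$ there is an even function $g_t$ on $\Sigma$ such
that $0\le\Gamma_t(y;x,x')\le g_t(x-x')$ for all $y,x,x'$, and
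\begin{align}
&\int g_t\,dx\le C,\qquad
\int g_t\,dx\le\frac1t+C\,\frac{\log t}{t^2}\quad\text{if }t\ge2,\label{mass}\\
&\int|x|^{20}g_t(x)\,dx\le C.\label{moment}
\end{align}
\item[(A4)] Let $\one=1/\ell$ be the constant function of norm one. For each
$t\ge2$,
$$\limsup_{n\to\infty}\E\Var\big(\beta^n(\one)\mid Y_t\big)\le C\,\frac{\log t}{t}.$$
\end{itemize}

\begin{theorem}\label{thm1}
Assume {\rm(A1)--(A4)}, and suppose that the finite dimensional distributions
of $(\phi(h))_{h\in\cS}$ under $\nu_n$ converge to those under a probability
measure $\nu$ on $\cS'$. Then $\nu$ has a square integrable logarithmic
derivative, and $(L,\FC)$ is essentially self-adjoint in $L^2(\nu)$. Moreover,
\begin{equation}\label{strong}
\lim_{n\to\infty}\|\beta^n(h)-b\|_{L^2(\nu_n)}=\|\beta(h)-b\|_{L^2(\nu)},
\qquad h\in\cS,\ b\in\FC .
\end{equation}
\end{theorem}

\subsection*{The $\Phi^4_3$ field}
Points of $a\Z^3$ are written $w=(\tau,x)$, where $\tau$ is the Euclidean
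time. We put $\int dw=a^3\sum_w$ and $\int d\tau=a\sum_\tau$. Fix $\lambda>0$
and $m\in\R$. Let $C_a$ be the kernel of $(1-\Delta)^{-1}$ on $a\Z^3$, and let
$c_a=-3\lambda C_a(0)+6\lambda^2\int C_a^3\,dw$ be the usual counterterm. The
lattice field $\mu_a$ is the infinite volume limit, with zero boundary values,
of the measures with weight
\begin{equation}\label{weight}
\exp\Big(-\int\Big[\frac12|\nabla\phi|^2+\frac\lambda4\phi^4
+\frac{m+c_a}2\phi^2\Big]dw\Big).
\end{equation}
Its susceptibility is $\chi_a(m)=\int\E\,\phi(0)\phi(w)\,dw$. We assume that
\begin{equation}\label{HT}
\sup_n\chi_{a_n}(m)<\infty .
\end{equation}
This is the standard definition of the high temperature phase. For every
$\lambda>0$ it holds for all $m$ above a finite critical value, and for every
$m>0$ it holds if $\lambda$ is small; see \cite{BFS2}, \cite{BD}.

Under \eqref{HT} the measures $\mu_{a_n}$ are tight on $\cS'(\R^3)$. By a
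$\Phi^4_3$ measure we mean any limit point $\mu$ (cf.\ \cite{BFS2},
\cite{GH}), and we pass to a subsequence converging to it. The sharp time
fields $\phi_\tau(h)$, $h\in\cS$, exist in $L^2(\mu)$, as recalled in Section
5. The \emph{vacuum measure} $\nu$ is the law of $\phi_0$ on $\cS'$. The
physical Hilbert space $\mathcal H$ and the Hamiltonian $H$ are given by the
Osterwalder--Schrader construction \cite{GJ}. Thus $\mathcal H$ is obtained
from the functions of the field at positive times with the inner product
$\E_\mu[\overline{\theta F}\,G]$, where $\theta$ is time reflection, and
$e^{-\tau H}$ is induced by time translation.

\begin{theorem}\label{thm2}
Let $\lambda>0$ and $m\in\R$ satisfy \eqref{HT}, let $\mu$ be a $\Phi^4_3$
measure, and let $\nu$ be its vacuum measure.
\begin{itemize}
\item[(i)] $\nu$ has a square integrable logarithmic derivative, and $(L,\FC)$
is essentially self-adjoint in $L^2(\nu)$.
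\item[(ii)] Under $\mu$, the process $(\phi_\tau)_{\tau\in\R}$ is Markov with
transition semigroup $e^{\tau\overline L/2}$.
\item[(iii)] The map $F\mapsto\E_\mu[F\mid\phi_0]$ identifies $\mathcal H$
with $L^2(\nu)$, and $H=-\frac12\overline L$. In particular, $H$ is
essentially self-adjoint on the cylinder functions of the time-zero field.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
In the situation of Theorem~\ref{thm2}, $H$ is the only self-adjoint operator
in $L^2(\nu)$ whose domain contains $\FC$ and which satisfies \eqref{araki}
for all $F,G\in\FC$. Furthermore, $(L,\FC)$ is Markov unique, and for
$1\le q\le2$ it has exactly one extension generating a $C_0$-semigroup on
$L^q(\nu)$.
\end{corollary}

\section{A--priori estimates}

In this section and the next we assume (A1)--(A4). We omit the index $n$ when
it is fixed. Constants $C,c>0$ do not depend on $n$ or on the parameters
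$t,r,N$ below. Further dependence is shown by subscripts.

\subsection*{The smoothed measures}
Let $\beta_t$ be the logarithmic gradient of the density of $Y_t$, and let
$\Lambda_t=-\nabla\beta_t$. Inside an expectation, a function with subscript
$t$ is evaluated at $Y_t$. Differentiation of the Gaussian kernel gives
\begin{equation}\label{basic}
\begin{gathered}
\nabla_y\E[F(\phi)\mid Y_t=y]=t\Cov(F,\phi\mid Y_t=y),\\
\beta_t=\E[\beta\mid Y_t]=-t\,\E[W_{1/t}\mid Y_t],\qquad
\Lambda_t=t-t^2\Gamma_t .
\end{gathered}
\end{equation}
The conditional laws of $\phi$ are exponential tilts of one another and have
bounded covariance. They are therefore uniformly sub-Gaussian, and all
derivatives of $\beta_t$ of order at least one are bounded. This justifies the
finite dimensional calculations below.

The process $r\mapsto\beta_r(Y_r)$ is a martingale in the filtration of
$(Y_r)_{r>0}$, and it converges to $\beta(\phi)$ in $L^2$. The quadratic
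variation of $Y$ is $r^{-2}dr$ times the identity. Hence It\^o's formula shows
that, for each bounded vector field $V$ evaluated at $Y_t$,
\begin{equation}\label{mart}
\E\,(\beta-\beta_t,V)^2=\int_t^\infty\E\|\Lambda_rV\|^2\,\frac{dr}{r^2}.
\end{equation}

The first lemma is a form of the criterion in \cite{BBD}, \cite{CE}. It uses
only (A1) and the part of (A3) up to \eqref{mass}. It will serve in Section 5
to verify the other conditions.

\begin{lemma}\label{poincare}
Let $F$ be smooth, with $F$ and $\nabla F$ of polynomial growth. Then
$\Var F(\phi)\le C\,\E\|\nabla F(\phi)\|^2$, and
$\E\Var(F(\phi)\mid Y_t)\le Ct^{-1}\E\|\nabla F(\phi)\|^2$ for $t>0$.
\end{lemma}

\begin{proof}
Let $F_r(y)=\E[F\mid Y_r=y]$. In the variable $s=1/r$, both the density of
$Y_r$ and its product with $F_r$ solve the heat equation. Thus
$\partial_sF_r=\frac12\Delta F_r+(\beta_r,\nabla F_r)$, and integration by
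parts gives
\begin{align*}
\frac d{dr}\E F_r^2&=r^{-2}\,\E\|\nabla F_r\|^2,\\
\frac d{dr}\E\|\nabla F_r\|^2&\ge2r^{-2}\,\E(\nabla F_r,\Lambda_r\nabla F_r)
\ge2\Big(\frac1r-\int g_r\Big)\E\|\nabla F_r\|^2 .
\end{align*}
As $r\to\infty$, $\nabla F_r=\E[\nabla F\mid Y_r]+\Cov(F,\beta\mid Y_r)$
converges to $\nabla F$ in $L^2$. By \eqref{mass}, the second line therefore
yields $\E\|\nabla F_r\|^2\le C\min(r^2,1)\,\E\|\nabla F\|^2$. Now integrate
the first line over $(0,\infty)$ and over $(t,\infty)$.
\end{proof}

We decompose
$$
\Lambda_t(y)=A_t+D_t(y),\qquad A_t=t-t^2g_t*,\qquad D_t(y)=t^2(g_t*-\,\Gamma_t(y)).
$$
By (A3), \emph{the kernel of $D_t(y)$ is nonnegative}, and $\|D_t(y)\|\le Ct$
for $t\ge2$. Put
$$\omega_t=\min(\jp,t),\qquad \eta_t=\E\|D_t\one\|^2 .$$

\begin{lemma}\label{symbols}
Let $t\ge2$.
\begin{itemize}
\item[(a)] $c\,\omega_t-C\log t\le A_t\le C\omega_t+C\log t$.
\item[(b)] $c\,\omega_t-C\log t\le\Lambda_t(y)\le t$ as quadratic forms, for
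every $y$.
\item[(c)] If $V$ is any random vector with $|V(x)|\le\gamma(x)$ for all $x$,
where $\gamma$ is deterministic, then $\E\|D_tV\|^2\le\eta_t\|\gamma\|^2$.
\item[(d)] $\int_t^\infty\eta_r\,r^{-2}dr\le Ct^{-1}\log^2t$ for all
$n\ge n(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The convolution operator $I_t=\E\Lambda_t=\E\,\beta_t\otimes\beta_t$ is
the Fisher information of $Y_t$. We have $I_t\le t$, and $I_t\le C\jp$ by (A2)
and Jensen's inequality. The covariance of $Y_t$ is at most $C\jp^{-1}+1/t$,
so the Cram\'er--Rao inequality gives $I_t\ge c\,\omega_t$. The kernel of
$I_t-A_t=\E D_t$ is nonnegative, so its symbol is largest in modulus at $p=0$.
By \eqref{mass},
$$|I_t(p)-A_t(p)|\le I_t(0)-A_t(0)\le C\log t .$$

(b) For every $u\in\R^\Sigma$,
\begin{align*}
(u,\Gamma_tu)&\le\iint g_t(x-x')\,\big(u(x)u(x')\big)^+dx\,dx'\\
&=\tfrac12(u,g_t*u)+\tfrac12(|u|,g_t*|u|).
\end{align*}
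Hence $\Lambda_t(y)\ge\frac12(A_t+A_t(0))$, and (a) applies.

(c) We have $|D_tV|\le D_t\gamma$ pointwise. The operator $\E D_t^2$ is a
convolution with a nonnegative kernel, so its norm is
$(\one,\E D_t^2\,\one)=\eta_t$.

(d) By (a), $\eta_r\le2\E\|\Lambda_r\one\|^2+C\log^2r$. Apply \eqref{mart}
with $V=\one$ and use (A4).
\end{proof}

In particular, \eqref{mart} and Lemma~\ref{symbols} give, for $h\in\cS$,
$t\ge2$ and $n\ge n(t)$,
\begin{equation}\label{betah}
\E\,(\beta-\beta_t,h)^2\le C_h\,t^{-1}\log^2t .
\end{equation}

From now on $N$ is a large integer, and $n$ is large depending on $N$. By
Lemma~\ref{symbols}(d) we can fix $t\in[N,2N]$, depending on $n$, such that
\begin{equation}\label{goodt}
\eta_t\le C\log^2N .
\end{equation}
We write $\omega=\omega_t$, and we put $\eps=1/20$ and $\sigma=1/10$.

\subsection*{Gradient bounds}
Let $L_t=\Delta+(\beta_t,\nabla\,\cdot)$ be the Dirichlet operator of the law
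of $Y_t$.

\begin{prop}\label{gradient}
There is $s_0>0$, depending only on the constants in {\rm(A2)--(A4)}, with the
following property. For $f\in\FC$ let
$u=\int_0^{s_0}e^{-s}e^{sL_t}f\,ds$. Then there is $\gamma\in\R^\Sigma$ such
that $|\nabla u(y)|\le\gamma$ pointwise on $\Sigma$ for every $y$, and
$$
\|\gamma\|^2+\E\|\omega\nabla u(Y_t)\|^2\le C_fN^\eps,\qquad
\|(1+|x|)^3\gamma\|\le C_{f,N}.
$$
\end{prop}

\begin{proof}
We have $|\nabla f|\le\gamma_0:=C_f\sum_i|h_i|$, where the $h_i$ are the test
functions occurring in $f$. Let $v_s=\nabla e^{sL_t}f$. Then
$v_s(y)=\E[J_s^*\nabla f(X_s)]$, where $X$ is the $L_t$-diffusion started at
$y$ and
$$\dot J_s=\big(-t+t^2\Gamma_t(X_s)\big)J_s,\qquad J_0=1 .$$
By the Dyson series and (A3), the kernel of $J_s$ lies between $0$ and the
kernel of $e^{-sA_t}$. Therefore $|v_s|\le\gamma_s:=e^{-sA_t}\gamma_0$. By
\eqref{mass}, $\|\gamma_s\|\le C_f\,t^{C_0s}$ with $C_0$ independent of $f$.
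By \eqref{moment}, $\|(1+|x|)^3\gamma_s\|\le C_{f,N}$ for $s\le1$. We take
$\gamma=\int_0^{s_0}\gamma_s\,ds$.

Choose $C_1$ such that $\tilde A=A_t+C_1\log t\ge c\,\omega$. Differentiating
the equation for $e^{sL_t}f$ gives
$$\partial_sv=L_tv-\tilde Av+(C_1\log t-D_t)v .$$
Take the inner product with $\tilde Av$ and the expectation. Since
$\E(L_tv,\tilde Av)\le0$, we obtain
\begin{align*}
\int_0^{s_0}\E\|\tilde Av_s\|^2ds
&\le\E(v_0,\tilde Av_0)+\int_0^{s_0}\E\|(C_1\log t-D_t)v_s\|^2ds\\
&\le C_f\,N^{2C_0s_0}\log^2N .
\end{align*}
The last step uses Lemma~\ref{symbols}(a),(c) and \eqref{goodt}. Any
$s_0\le1$ with $2C_0s_0<\eps$ will do.
\end{proof}

\subsection*{Removal of high frequencies}
The function $u$ depends on all lattice modes. We shall average out the modes
above frequency $N$, keeping some pointwise control of the gradient.

Let $\psi\in\cS$ be the tensor product of two Meyer scaling functions
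\cite{Me}. Its integer translates are orthonormal, $\hat\psi=1$ on
$\{|p|_\infty\le2\pi/3\}$, and $\hat\psi=0$ outside $\{|p|_\infty\le4\pi/3\}$.
Put $\psi_j(x)=N\psi(Nx-j)$. The index $j$ runs through $(\Z/N\ell\Z)^2$, and
we use representatives closest to the origin. For large $n$, Poisson summation
shows that the $\psi_j$ are orthonormal in $\R^\Sigma$. It also shows that the
orthogonal projection $P$ onto their span fixes all functions with frequencies
in $\{|p|_\infty\le2N\}$. Let $\Pi=1-P$. Then, for all $v\in\R^\Sigma$,
\begin{equation}\label{P}
\|\Pi v\|\le N^{-1}\|\omega v\|,\qquad
(\Pi v,\omega\Pi v)\ge N\|\Pi v\|^2,\qquad
\|\jp Pv\|\le C\|\omega Pv\| .
\end{equation}
The kernel of $P$ satisfies $|P(x,x')|\le\pi_N(x-x')$, where
$\pi_N(x)=CN^2(1+N|x|)^{-10}$.

Let $Z=PY_t$. For a smooth function $w$ whose derivatives of order at least
one are bounded, define
$$w^\flat(y)=\E[w(Y_t)\mid Z=Py].$$
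Differentiating the conditional density, we find that at $Y_t$
\begin{equation}\label{zeta}
\nabla w^\flat=\E[P\nabla w\mid Z]+\zeta,\qquad\zeta=\Cov(w,P\beta_t\mid Z).
\end{equation}

\begin{prop}\label{projection}
For $N$ large the following hold.
\begin{itemize}
\item[(a)] For each value of $Z$,
$$\Var(w\mid Z)\le CN^{-1}\E[\|\Pi\nabla w\|^2\mid Z],\qquad
\|\zeta\|^2\le C\,\E[\|\Pi\nabla w\|^2\mid Z].$$
\item[(b)] Suppose $|\nabla w(y)|\le\gamma$ pointwise for every $y$. Then
$|\zeta|\le\gamma'$ pointwise for a deterministic $\gamma'$ with
$\|\gamma'\|\le CN^{1-\sigma}\|\gamma\|$, and
$$|(\nabla w^\flat,\psi_j)|\le C_N(1+|j|)^{-3}\,\|(1+|x|)^3\gamma\| .$$
\end{itemize}
\end{prop}

\begin{proof}
Fix the value of $Z$. The conditional law of $Y_t$ lives on a translate of the
range of $\Pi$. Its potential has Hessian $\Pi\Lambda_t\Pi\ge cN\Pi$, by
Lemma~\ref{symbols}(b) and \eqref{P}. The variance bound is thus the
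Poincar\'e inequality for a uniformly log-concave measure.

Let $X$ be the Langevin diffusion of this conditional law, and let $J$ solve
$\dot J_s=-\Pi\Lambda_t(X_s)\Pi J_s$, $J_0=\Pi$. The Helffer--Sj\"ostrand
representation of covariances \cite{HS} gives
\begin{equation}\label{HS}
\zeta=-\E[P\Lambda_tU\mid Z],\qquad
U(y)=\int_0^\infty\E_y\big[J_s^*\,\Pi\nabla w(X_s)\big]\,ds .
\end{equation}
We have $\|J_s\|\le e^{-cNs}$ and $\|\Lambda_t\|\le CN$, and the conditional
law is invariant for $X$. This proves (a).

For (b) we conjugate with a weight, as in \cite{CT}. For a point $x_0$ of the
continuous torus let $\varrho(x)=\varrho_{x_0}(x)=(1+N^\sigma|x-x_0|)^{-3}$.
We claim that, as $N\to\infty$,
\begin{equation}\label{conj}
\|\varrho P\varrho^{-1}-P\|=o(1),\qquad
\|\varrho\Lambda_t(y)\varrho^{-1}-\Lambda_t(y)\|=o(N),
\end{equation}
uniformly in $x_0$, $y$ and large $n$. Let $k(x)=(1+N^\sigma|x|)^3-1$. By
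Schur's test the two norms are at most $\int\pi_Nk\le CN^{\sigma-1}$ and
$t^2\int g_tk$, respectively. By Lemma~\ref{symbols}(a),
$$t^2\int g_t(x)(1-\cos px)\,dx=A_t(p)-A_t(0)\le C(|p|+\log t).$$
The average of $\cos px$ over $|p|_\infty\le10N^{2\sigma}$ is at most
$\frac12$ when $|x|\ge N^{-2\sigma}$. Hence
$t\int_{|x|\ge N^{-2\sigma}}g_t\le CN^{2\sigma-1}$. We split $\int g_tk$ at
$|x|=N^{-2\sigma}$ and $|x|=N^\sigma$, and use \eqref{moment} on the outer
region. This gives
$$
t\int g_tk\le C\big(N^{-\sigma}+N^{8\sigma-1}+N^{1-14\sigma}\big)=o(1),
$$
and \eqref{conj} follows.

Now let $v$ lie in the range of $\Pi$. By \eqref{conj},
$\|P\varrho v\|=o(1)\|\varrho v\|$, and therefore
$$
(\varrho v,\varrho\,\Pi\Lambda_t\Pi v)
\ge(\varrho v,\Pi\Lambda_t\Pi\,\varrho v)-o(N)\|\varrho v\|^2
\ge cN\|\varrho v\|^2 .
$$
The operator $J_s^*$ is a time-ordered exponential of the operators
$-\Pi\Lambda_t\Pi$, so $\|\varrho J_s^*v\|\le e^{-cNs}\|\varrho v\|$. From
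\eqref{HS}, \eqref{conj} and \eqref{zeta} we get
$\|\varrho\zeta\|+\|\varrho\nabla w^\flat\|\le C\|\varrho\gamma\|$. Since
$\zeta=P\zeta$,
$$
|\zeta(x)|\le\|\pi_N(x-\cdot)\varrho_x^{-1}\|\,\|\varrho_x\zeta\|
\le CN\|\varrho_x\gamma\|=:\gamma'(x).
$$
Here $\|\gamma'\|=CN\|\varrho_0\|\,\|\gamma\|\le CN^{1-\sigma}\|\gamma\|$. In
the same way, $|(\nabla w^\flat,\psi_j)|\le C\|\varrho_{j/N}\gamma\|$. It
remains to note that $\varrho_{x_0}(x)\le(1+|x_0|)^{-3}(1+|x|)^3$.
\end{proof}

\section{Proof of the uniqueness criterion}

Let $L^n=\Delta+(\beta^n,\nabla\,\cdot)$ on $\R^\Sigma$, and let $\|\cdot\|_n$
be the norm of $L^2(\nu_n)$. Put $Qw(\phi)=\E[w(Y_t)\mid\phi]$. This Gaussian
convolution is a contraction from $L^2$ of the law of $Y_t$ to $L^2(\nu_n)$.

\begin{prop}\label{resolvent}
Let $f$ and $u$ be as in Proposition~\ref{gradient}, and let $F=Qu^\flat$.
Then for large $N$ and $n\ge n(N)$,
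$$\|f-(1-L^n)F\|_n\le e^{-s_0}\|f\|_n+C_f\,N^{(\eps-\sigma)/2}\log N .$$
\end{prop}

\begin{proof}
The constants in this proof may depend on $f$. Write
$V=\nabla u^\flat=V_1+\zeta$ as in \eqref{zeta}. Then
$|V_1|\le\pi_N*\gamma$ and $|\zeta|\le\gamma'$, where
$\|\pi_N*\gamma\|^2\le CN^\eps$ and $\|\gamma'\|^2\le CN^{2-2\sigma+\eps}$.
Proposition~\ref{gradient} and \eqref{P} give
$\E\|\Pi\nabla u\|^2\le CN^{-2+\eps}$. By Proposition~\ref{projection}(a) and
the bound $\omega\le2N$, it follows that
\begin{equation}\label{small}
\E(u-u^\flat)^2\le CN^{-3+\eps},\quad
\E\|\zeta\|^2\le CN^{-2+\eps},\quad
\E\|\omega V\|^2\le CN^\eps .
\end{equation}
Since $Q$ commutes with differentiation,
\begin{equation}\label{split}
\begin{split}
(1-L^n)F={}&Q(1-L_t)u-Q(u-u^\flat)\\
&+QL_t(u-u^\flat)-\E[(\beta-\beta_t,V)\mid\phi].
\end{split}
\end{equation}
The first term equals $Qf-e^{-s_0}Qe^{s_0L_t}f$. We have
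$\E(f(Y_t)-f(\phi))^2\le C/N$, and $e^{s_0L_t}$ is an $L^2$-contraction. So
this term differs from $f$ by at most $e^{-s_0}\|f\|_n+CN^{-1/2}$ in norm. The
second term is bounded by \eqref{small}.

\emph{The third term.} Let $\cE(w,w')=\E(\nabla w,\nabla w')$ be the Dirichlet
form of $L_t$, and write $\cE(w)=\cE(w,w)$. For a bounded function $\rho$ let
$\rho_t=\E[\rho(\phi)\mid Y_t]$. By \eqref{basic} and $\|\Gamma_t\|\le C/t$,
we have $\cE(\rho_t)\le Ct\|\rho\|_n^2$. As
$\E[\rho\,QL_tw]=-\cE(\rho_t,w)$, this implies
\begin{equation}\label{dual}
\|QL_tw\|_n^2\le CN\,\cE(w).
\end{equation}
The vector $V$ is $Z$-measurable and lies in the range of $P$. Hence
$\cE(u-u^\flat,u^\flat)=-\E(\zeta,V)$, and so
$$
\cE(u-u^\flat)=-\E[(u-u^\flat)L_tu]+\E\Cov\big(u,(\beta_t,V)\mid Z\big).
$$
Here $|L_tu|\le3\sup|f|$. Next, Proposition~\ref{projection}(a) gives
$\E\Var((\beta_t,V)\mid Z)\le CN^{-1}\E\|\Lambda_tV\|^2$. We write
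$\Lambda_tV=A_tV+D_tV_1+D_t\zeta$ and use Lemma~\ref{symbols}, \eqref{goodt}
and \eqref{small}. This yields $\E\|\Lambda_tV\|^2\le CN^\eps\log^2N$. By the
Cauchy--Schwarz inequality,
$$\cE(u-u^\flat)\le C\big(\E(u-u^\flat)^2\big)^{1/2}\le CN^{(-3+\eps)/2}.$$
By \eqref{dual}, the third term of \eqref{split} has norm at most
$CN^{(-1+\eps)/4}$.

\emph{The fourth term.} We use \eqref{mart} with
$\Lambda_rV=A_rV+D_rV_1+D_r\zeta$. Lemma~\ref{symbols}(a) and \eqref{P} give
$\|A_rV\|\le C\log r\,\|\omega V\|$. Together with
Lemma~\ref{symbols}(c),(d), this shows that
$$
\int_t^\infty\big(\E\|A_rV\|^2+\E\|D_rV_1\|^2\big)\frac{dr}{r^2}
\le CN^{-1+\eps}\log^2N .
$$
For the remaining part, let $r_0=N^{2-\sigma}$. We use $\|D_r\|\le Cr$ for
$r\le r_0$, and the pointwise bound $|\zeta|\le\gamma'$ for $r>r_0$. Then
$$
\int_t^\infty\E\|D_r\zeta\|^2\frac{dr}{r^2}
\le Cr_0\,\E\|\zeta\|^2+C\|\gamma'\|^2\,\frac{\log^2r_0}{r_0}
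\le CN^{\eps-\sigma}\log^2N .
$$
Adding the four bounds proves the proposition.
\end{proof}

The function $F$ depends only on the coordinates $z_j=\phi(\psi_j)$. Their
number still grows with $n$, and the next lemma deals with this.

\begin{lemma}\label{truncation}
Fix $N$. Let $w_n$ satisfy the hypothesis of Proposition~\ref{projection}{\rm(b)},
with $\|(1+|x|)^3\gamma\|$ bounded in $n$. Write $Qw_n^\flat=\Phi_n(z)$, and
let $\Phi_n^R$ be obtained from $\Phi_n$ by setting $z_j=0$ for $|j|>R$. Then
each derivative of $\Phi_n^R$ of order at least one is bounded uniformly in
$n$, and
$$
\lim_{R\to\infty}\limsup_{n\to\infty}
\big(\|\Phi_n-\Phi_n^R\|_n+\|L^n(\Phi_n-\Phi_n^R)\|_n\big)=0 .
$$
\end{lemma}

\begin{proof}
Constants may now depend on $N$ and on the sequence $(w_n)$. Put
$c_j=(1+|j|)^{-3}$, which is summable over $\Z^2$. We have
$|\partial_iw_n^\flat|\le Cc_i$. Further derivatives of $\Phi_n$ can be put on
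the Gaussian kernel, so
$|\partial^\alpha\partial_i\Phi_n|\le C_{|\alpha|}c_i$ for every multi-index
$\alpha$. Let $d_R=\sum_{|i|>R}c_i|z_i|$. By (A2), $\|d_R\|_n\to0$ as
$R\to\infty$, uniformly in $n$. Also $|\Phi_n-\Phi_n^R|\le Cd_R$. Since $L^n$
acts on functions of $z$ as
$\sum_j(\partial_j^2+\beta^n(\psi_j)\partial_j)$,
\begin{align*}
|L^n(\Phi_n-\Phi_n^R)|\le{}&C\sum_{|j|>R}(1+|\beta^n(\psi_j)|)\,c_j\\
&+C\sum_{|j|\le R}(1+|\beta^n(\psi_j)|)\min(c_j,d_R).
\end{align*}
By (A2), $\|\beta^n(\psi_j)\|_n\le C$. By dominated convergence in $j$, it is
thus enough to show that
$\lim_R\limsup_n\|\beta^n(\psi_j)\min(1,d_R)\|_n=0$ for each $j$. By
\eqref{betah} we may replace $\beta^n(\psi_j)$ by $(\beta_r,\psi_j)$, with $r$
large and fixed. By \eqref{basic} the fourth moment of this variable is
bounded in $n$, so H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
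For $F\in\FC$ and $h\in\cS$, condition (A2) gives
$|\int(\nabla F,h)\,d\nu_n|\le C_h\|F\|_n$. This inequality passes to the
limit, so $\beta(h)\in L^2(\nu)$ exists. Moreover
\begin{equation}\label{weak}
\int\beta^n(h)\,b\,d\nu_n\to\int\beta(h)\,b\,d\nu,\qquad b\in\FC .
\end{equation}
We shall use the following form of lower semicontinuity. If
$X_n\in L^2(\nu_n)$, $X\in L^2(\nu)$ and
$\int X_nb\,d\nu_n\to\int Xb\,d\nu$ for all $b\in\FC$, then
$\|X\|_{L^2(\nu)}\le\liminf\|X_n\|_n$.

Let $f\in\FC$ and $\delta>0$. By Proposition~\ref{resolvent}, and
Lemma~\ref{truncation} with $w_n=u$, we can choose first $N$ and then $R$ such
that
$$
\limsup_n\|f-(1-L^n)\Phi_n^R\|_n\le e^{-s_0}\|f\|_{L^2(\nu)}+\delta .
$$
The functions $\Phi_n^R$ depend on a fixed finite set of variables
$\phi(\psi_j)$. They are bounded uniformly in $n$, and so is each of their
derivatives. Along a subsequence they converge locally uniformly, with all
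derivatives, to some $F\in\FC$. For $b\in\FC$,
$$
\int b\,L^n\Phi_n^R\,d\nu_n=-\int(\nabla b,\nabla\Phi_n^R)\,d\nu_n
\to\int b\,LF\,d\nu .
$$
Hence $\|f-(1-L)F\|_{L^2(\nu)}\le e^{-s_0}\|f\|_{L^2(\nu)}+\delta$.

Suppose that $\rho\in L^2(\nu)$ is orthogonal to $(1-L)\FC$. Then
$|\int\rho f\,d\nu|\le e^{-s_0}\|\rho\|_{L^2(\nu)}\|f\|_{L^2(\nu)}$ for all
$f$ in the dense set $\FC$. As $s_0>0$ does not depend on $f$, this forces
$\rho=0$. So $1-L$ has dense range, and the nonpositive symmetric operator $L$
is essentially self-adjoint.

It remains to prove \eqref{strong}. By \eqref{weak} and lower semicontinuity,
it suffices to show that $\limsup\|\beta^n(h)\|_n\le\|\beta(h)\|_{L^2(\nu)}$.
We work along a subsequence realizing the upper limit. Take
$w_n=(\beta_t,h)$. Its gradient $-\Lambda_th$ is bounded pointwise by
$t|h|+t^2g_t*|h|$, so Lemma~\ref{truncation} applies. Also
$\E\|\Lambda_th\|^2\le C_h\log^2N$. By \eqref{betah} and
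Proposition~\ref{projection}(a),
$$
\|\beta^n(h)-\Phi_n\|_n^2\le\E\big(\beta^n(h)-w_n^\flat(Y_t)\big)^2
\le C_hN^{-1}\log^2N .
$$
For fixed $N$ the fourth moments of $\Phi_n$ are bounded, by \eqref{basic}.
Given $\delta>0$, we can therefore choose $N$, $R$ and a $1$-Lipschitz
function $\vartheta\in C_b^\infty(\R)$, equal to the identity on a large
interval, such that
$\limsup\|\beta^n(h)-\vartheta(\Phi_n^R)\|_n\le\delta$. Along a further
subsequence, $\vartheta(\Phi_n^R)$ converges locally uniformly to some
$b\in\FC$. Then $\limsup\|\beta^n(h)-b\|_n\le\delta$, and so
$\|\beta(h)-b\|_{L^2(\nu)}\le\delta$. We conclude that
$\limsup\|\beta^n(h)\|_n\le\|\beta(h)\|_{L^2(\nu)}+2\delta$.
\end{proof}

\section{Application to the $\Phi^4_3$ field in infinite volume}

We assume \eqref{HT}. Constants may depend on $\lambda$, $m$ and the supremum
in \eqref{HT}, and we discard finitely many $n$ when convenient. Besides
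$\mu_a$ we use the measure with weight \eqref{weight} on the cylinder
$a\Z\times\Sigma$. Theorem~\ref{thm1} will be applied to its time-zero
marginal $\nu_n$, with $\ell_n$ sufficiently large.

\subsection*{Known results}
Let $G$ denote the two-point function and $U_4$ the connected four-point
function. Let $\hat p^2=\sum_i\hat p_i^2$, with
$\hat p_i^2=2a^{-2}(1-\cos ap_i)$, be the symbol of $-\Delta$. We use the
following facts. In (I1) and (I2) the mass term may depend on the site.

\begin{itemize}
\item[(I1)] $G$ is nonnegative and decreases when the mass term is increased
\cite{GJ}. In an arbitrary external field, the covariance of $\phi(w)$ and
$\phi(w')$ lies between $0$ and its value $G(w,w')$ at zero field. This is the
FKG inequality together with the inequality of \cite{DSS}; see
\cite[Section 2]{BD} for $\phi^4$ measures.
\item[(I2)] The Lebowitz and skeleton inequalities hold \cite{BFS1},
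\cite{BFS2}:
$$0\le-U_4(w_1,\dots,w_4)\le6\lambda\int\prod_iG(w_i,w)\,dw .$$
In the translation invariant case, put $J=6\lambda^2G^3$ and
$\Theta=G\cdot(G^2*G^2)$. Then $-\lambda U_4(0,0,0,\cdot)=J*G-\cR$ with
$0\le\cR\le54\lambda^3\,\Theta*G$.
\item[(I3)] On the lattice and on the cylinder, Gaussian domination holds
\cite{FSS}:
$$\E\exp\Big(\int f\cdot\nabla\phi\Big)\le\exp\Big(\frac12\int|f|^2\Big).$$
In particular $\hat G(p)\le1/\hat p^2$. On $a\Z^3$, this bound, \eqref{HT} and
the Messager--Miracle-Sol\'e inequalities give (see \cite[Section 5]{ADC})
\begin{equation}\label{Gx}
G(w)\le C\min\big((|w|+a)^{-1},|w|^{-3}\big).
\end{equation}
\item[(I4)] The time slices $\phi_\tau=\phi(\tau,\cdot)$ of the cylinder
measure form a stationary reversible Markov chain, whose one-step operator
satisfies $0\le T\le1$ in $L^2(\nu_n)$. On $a\Z^3$, the corresponding spectral
representation \cite[Section 5]{ADC} shows that $\hat G$, as a function of any
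one $\hat p_i^2\in[0,4a^{-2}]$, is a positive mixture of reciprocals of
positive affine functions.
\item[(I5)] Fix $a$, and suppose the susceptibility is finite. As
$\ell\to\infty$, the cylinder measures converge to $\mu_a$, and their
two-point functions decay exponentially, uniformly in large $\ell$. This is
the usual consequence of the Simon--Lieb inequality \cite{Si}, \cite{Li}.
\item[(I6)] There are arbitrarily large $M$ such that
$1/(2M)\le\chi_a(m+M)\le2/M$ for all $a=a_n$; see \cite{BFS2} and
\cite[Section 4.1]{BD}. In particular $\chi_a(m)\ge c$.
\end{itemize}

We record some consequences of integration by parts, valid on the lattice and
on the cylinder. Put
$$\kappa=m+c_a+3\lambda G(0),\qquad\alpha=\kappa-\int J\,dw .$$
By (I2), the Schwinger--Dyson equation for $G$ reads
\begin{equation}\label{SD}
\big(\hat p^2+\alpha+\hat J(0)-\hat J(p)\big)\hat G(p)=1-\hat\cR(p).
\end{equation}
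Young's inequality gives $\|\Theta\|_1\le\|G\|_2\|G\|_{8/3}^4$. This is
bounded as long as $\int G\le C$ and $G(w)\le C+C(|w|+a)^{-1}$. Taking $p=0$
in \eqref{SD}, we then find
\begin{equation}\label{alpha}
1/\hat G(0)-C\le\alpha\le1/\hat G(0).
\end{equation}
Consequently $\kappa\le C\log(1/a)$.

For a finitely supported function $\xi$, the logarithmic derivative of the
Euclidean measure in the direction $\xi$ is
$$
\beta^E(\xi)=\int\phi\,\Delta\xi-X(\xi),\qquad
X(\xi)=\int\big(\lambda\phi^3+(m+c_a)\phi\big)\xi .
$$
It satisfies $\E\beta^E(\xi)^2=\int\xi(\kappa-\Delta)\xi$ and
$\E[\beta^E(\xi)\int\phi\,\Delta\xi]=\int|\nabla\xi|^2$. The Cram\'er--Rao
inequality and the infrared bound therefore give, respectively,
\begin{equation}\label{X}
\hat G(p)\ge\frac1{\hat p^2+\kappa},\qquad
\E X(\xi)^2\le\kappa\int\xi^2 .
\end{equation}

\subsection*{The two-point function}

\begin{lemma}\label{bulk}
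On $a\Z^3$ we have $0\le1/\hat G(p)-\hat p^2\le C\log(2+|p|)$.
\end{lemma}

\begin{proof}
Let $S(p)=1/\hat G(p)-\hat p^2$. It is nonnegative by (I3). By \eqref{X},
$S\le C\log(1/a)$, which settles the case $|p|_\infty>\pi/(4a)$. Otherwise put
$K=\max(|p|_\infty,K_0)$, with $K_0$ a large constant. By \eqref{Gx},
$\hat J(0)-\hat J(k)\le C\log(2+|k|)$. So \eqref{SD} and \eqref{alpha} give
$$0\le1-\hat k^2\hat G(k)\le C\,\frac{\log(2+|k|)}{\hat k^2}+\hat\cR(k).$$
We integrate this against $e^{-\hat k^2/K^2}$, which is the Fourier transform
of a nonnegative function. By (I2), the last term contributes at most
$C\|\Theta\|_1\int\hat G(k)e^{-\hat k^2/K^2}dk\le CK$. The total is at most
$CK\log K$. Hence there is $k\in[K,2K]^3$ with
$1-\hat k^2\hat G(k)\le CK^{-2}\log K$. If $K_0$ is large, this gives
$S(k)\le C\log K$.

If $\varsigma$ is a positive measure and the $l_z$ are positive affine
functions, then
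$$
\Big(\int l_z^{-1}d\varsigma\Big)^{-1}
=\inf\Big\{\int q_z^2\,l_z\,d\varsigma:\ \int q_z\,d\varsigma=1\Big\}
$$
is concave. By (I4), $S$ is thus a nonnegative concave function of each
$\hat p_i^2\in[0,4a^{-2}]$. Increasing one of these variables to a value at
most $2a^{-2}$ can therefore reduce $S$ by at most a factor $2$. Since
$\hat p_i^2\le\hat k_i^2\le2a^{-2}$, we obtain $S(p)\le8S(k)$.
\end{proof}

We now pass to the cylinder. Let $M$ be as in (I6). Its value will be fixed in
the next proof, in terms of the constants found so far. Denote for the moment
the two-point function of the cylinder by $G^\ell$, and extend it by zero
outside the central fundamental domain. By (I5), for all $\ell\ge\ell_0(n)$,
\begin{equation}\label{close}
\int(1+|w|)^{20}\,|G^\ell-G|\,dw\le a^{10},
\end{equation}
both for the mass $m$ and for the mass $m+M$. By \eqref{X},
$\hat G\ge ca^2$, so Lemma~\ref{bulk} remains true on these cylinders.

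From now on $G$ refers to the cylinder. By \eqref{Gx} and \eqref{close},
\begin{equation}\label{Gcyl}
G(w)\le C+\frac C{|w|+a},\qquad
\int G\,dw+\int_{|\tau|\ge1}G(\tau,0)\,d\tau\le C .
\end{equation}
Let $p_0$ be the variable dual to $\tau$. Integrating
$\hat G\le\min(C,1/\hat p^2)$ over $p_0$ gives the first inequality of (A2).
It also gives $\int_\Sigma G(\tau,x)\,dx\le C$.

\subsection*{A mass term on the time-zero plane}
Let $G^{s,t}$ be the two-point function on the cylinder when $m$ is replaced
by $m+s$ and the weight is multiplied by $\exp(-\frac t2\|\phi_0\|^2)$.
Conditioning on $Y_t=\phi_0+W_{1/t}$ produces exactly this factor, together
with an external field on the plane $\tau=0$. By (I1), the covariance bound in
(A3) therefore holds with
$$g_t(x)=G^{0,t}\big((0,0),(0,x)\big)\le G(0,x).$$
Put $k^s(\tau,\tau')=\int_\Sigma G^{s,t}((\tau,0),(\tau',x))\,dx$, so that
$\int g_t=k^0(0,0)$.

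\begin{lemma}\label{defect}
For $t\ge2$,
$$
\sup_\tau k^0(\tau,\tau')\le C\Big(|\tau'|+\frac1t\Big),\qquad
k^0(0,0)\le\frac1t+C\,\frac{\log t}{t^2}.
$$
\end{lemma}

\begin{proof}
Since $k^0\le C$, we may assume that $t$ is large. We first treat the mass
$m+M$, to which $\kappa$, $J$, $\alpha$ and $T$ refer in this proof. By
\eqref{alpha} and (I6), $M/3-C\le\alpha\le3M$. Here $C$ does not depend on
$M$, because $G^{M,0}\le G$.

\emph{Step 1: the loss of variance.} For $w=(\tau,x)$ let
$$v(\tau)=G^{M,0}(w,w)-G^{M,t}(w,w)\ge0 .$$
By (I1),
$G^{M,t}(w,w)\ge\E\Var(\phi(w)\mid Y_t)\ge\E\Var(\phi(w)\mid\phi_0)$. Hence
$$v(\tau)\le\E\big(T^{|\tau|/a}\phi_0(x)\big)^2\le G(2\tau,0).$$
On the other hand, differentiation in $t$ and the Lebowitz inequality give
$$
v(\tau)\le t\int_\Sigma G(\tau,x)^2dx\le Ct\log\Big(2+\frac1{|\tau|+a}\Big).
$$
Use the second bound where $|\tau|+a<t^{-2}$, and the first bound elsewhere.
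With \eqref{Gcyl} this gives the first of the inequalities
\begin{equation}\label{v}
\int v\,d\tau\le C\log t,\qquad
\int\min(|\tau|^{1/2},1)\,v\,d\tau\le C .
\end{equation}
The second follows from $v(\tau)\le G(2\tau,0)$ alone. The constants do not
depend on $M$.

\emph{Step 2: a one-dimensional inequality.} Let $k=k^M(\cdot,\tau')$,
$j(\tau)=\int_\Sigma J(\tau,x)\,dx$ and
$\delta_{\tau'}=a^{-1}1_{\{\tau'\}}$. In the Schwinger--Dyson equation for
$G^{M,t}$ we bound $-U_4$ by (I2) and use $G^{M,t}\le G^{M,0}$. After
integration over the plane at height $\tau'$ we obtain
\begin{equation}\label{sub}
\mathcal Kk\le\delta_{\tau'}+3\lambda vk,\qquad
\mathcal Kf:=-\partial_\tau^2f+\kappa f-j*f+t\delta_0f .
\end{equation}
The operator $-\mathcal K$ generates a symmetric random walk on $a\Z$, killed
at rate $\alpha+t\delta_0$. Its Green function $\cG$ therefore satisfies
$0\le\cG(\tau,\tau')\le\cG(\tau',\tau')$ and
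\begin{equation}\label{green}
\alpha\int\cG(\tau,\tau')\,d\tau+t\,\cG(0,\tau')=1,\qquad
\cG(\tau',\tau')=\sup_f\frac{f(\tau')^2}{\int f\,\mathcal Kf\,d\tau}.
\end{equation}
Since
$\int f\,\mathcal Kf\ge\int(|\partial_\tau f|^2+\alpha f^2)+tf(0)^2$, the
second formula gives
$$
\cG(\tau',\tau')\le\min\Big(|\tau'|+\frac1t,\ \alpha^{-1/2}\Big)
\le\alpha^{-1/4}\min(|\tau'|^{1/2},1)+\frac1t .
$$
By \eqref{v}, we can now fix $M$ so large that
$3\lambda\int\cG(\tau,\tau)v(\tau)\,d\tau\le\frac12$ for all large $t$.
Applying $\cG$ to \eqref{sub} gives
\begin{equation}\label{duh}
k\le\cG(\cdot,\tau')+3\lambda\,\cG(vk).
\end{equation}
As $k$ is bounded, it follows that $\sup k\le2(|\tau'|+1/t)$.

Now take $\tau'=0$. Then $\int vk\le Ct^{-1}\log t$. Integrating \eqref{sub}
over $\tau$, we get
\begin{equation}\label{kM}
t\,k(0)\le1+Ct^{-1}\log t .
\end{equation}
By \eqref{Gcyl}, $\int j(\tau)\min(\tau^2,1)\,d\tau\le C$. So the choice
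$f=(1-|\tau|)^+$ in \eqref{green} shows that $\cG(0,0)\ge1/(t+C)$, and hence
that $\int\cG(\tau,0)\,d\tau\le C/t$. Integration of \eqref{duh} then yields
$\int k\le Ct^{-1}\log t$.

\emph{Step 3: removal of the extra mass.} By the Lebowitz inequality,
$$
0\le-\partial_sk^s(\tau,\tau')\le\int k^s(\tau,\tau'')\,k^s(\tau'',\tau')\,d\tau'' .
$$
The symmetric kernel $k^s$ has row integrals at most $\int G\le C$. By
Gronwall's lemma, the supremum and the integral of $k^s(\cdot,\tau')$ grow by
at most a factor $e^{CM}$ as $s$ decreases from $M$ to $0$. This proves the
first assertion. It also gives
$$
k^0(0,0)-k^M(0,0)\le\int_0^M\!\!\int k^s(\tau,0)^2\,d\tau\,ds\le C\,\frac{\log t}{t^2}.
$$
Together with \eqref{kM}, this proves the second assertion.
\end{proof}

\subsection*{Verification of the hypotheses}

\begin{prop}\label{verify}
If $\ell_n$ grows sufficiently fast, the time-zero marginals $\nu_n$ satisfy
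{\rm(A1)--(A4)}.
\end{prop}

\begin{proof}
\emph{The transfer operator.} By (I1) and Lemma~\ref{defect}, the covariance
operator of $\phi_a$ given $Y_t=y$ has norm at most
$k^0(a,a)\le C(a+1/t)$. Letting $t\to\infty$, we see that the covariance of
$\phi_a$ given $\phi_0$ has norm at most $Ca$. The two slices interact through
the factor $\exp(a^{-1}(\phi_0,\phi_a))$, so
$\nabla TF=a^{-1}\Cov(F(\phi_a),\phi_a\mid\phi_0)$. With
$\langle\cdot,\cdot\rangle$ denoting the inner product of $L^2(\nu_n)$, it
follows that
\begin{equation}\label{smoothing}
\E\|\nabla TF\|^2\le Ca^{-1}\,\E\Var(F(\phi_a)\mid\phi_0)
=Ca^{-1}\langle F,(1-T^2)F\rangle .
\end{equation}
Put $B=a^{-1}(1-T)$. The logarithmic derivative of $\nu_n$ is
$\beta^n(h)=\E[\beta^E(h1_{\{\tau=0\}})\mid\phi_0]$. Explicitly,
\begin{equation}\label{betaB}
\beta^n(h)=-2B\phi(h)+r(h),\qquad r(h)=a\,\phi(\Delta_xh)-X(h1_{\{\tau=0\}}).
\end{equation}
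By \eqref{X} and the first inequality of (A2),
\begin{equation}\label{r}
\E\,r(h)^2\le Ca^2(h,|p|^3h)+Ca\log(1/a)\,\|h\|^2 .
\end{equation}
The function $T\phi(h)$ is Lipschitz, so $\beta^n$ has polynomial growth. The
other parts of (A1) are clear.

\emph{Condition} (A3). Lemma~\ref{defect} gives \eqref{mass}, so
Lemma~\ref{poincare} is available. Combined with \eqref{smoothing}, it shows
that $\|TF\|_n^2\le Ca^{-1}(\|F\|_n^2-\|TF\|_n^2)$ for bounded $F$ of mean
zero. Thus $T\le e^{-ca}$ on functions of mean zero. For $\tau\ge1$ we obtain
$G(\tau,x)\le e^{-c(\tau-1)}G(1,0)\le Ce^{-c\tau}$, uniformly in
$\ell\ge\ell_0(n)$. Let $\ell\to\infty$ and use the symmetry of $a\Z^3$. Then
the two-point function of $\mu_a$ is at most $Ce^{-c|w|}$ for
$|w|_\infty\ge1$. With \eqref{Gx}, \eqref{close} and $g_t\le G(0,\cdot)$, this
proves \eqref{moment}.

\emph{Condition} (A2). Let $p$ denote the spatial momentum, and put
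$q(p_0,p)=1-\hat p_0^2\hat G(p_0,p)$. By Lemma~\ref{bulk},
\begin{equation}\label{q}
0\le q(p_0,p)\le\min\Big(1,\ C\,\frac{|p|^2+\log(2+|p_0|)}{p_0^2}\Big).
\end{equation}
Take the second difference of
$\tau\mapsto\langle\phi(h),T^{|\tau|/a}\phi(h)\rangle$ at $\tau=(i+1)a$, where
$i\ge0$. This shows that the quadratic form
$h\mapsto\langle B\phi(h),T^iB\phi(h)\rangle$ has the symbol
\begin{equation}\label{symb}
\int_{-\pi/a}^{\pi/a}q(p_0,p)\cos\big((i+1)ap_0\big)\,\frac{dp_0}{2\pi}.
\end{equation}
Here we used that the cosine has integral zero. For $i=0$ the symbol is at
most $C\jp$, by \eqref{q}. Now \eqref{betaB} and \eqref{r} give the second
inequality of (A2).

\emph{Condition} (A4). Fix $t\ge2$ and let $a\le1/t$. Put $F=B\phi(\one)$ and
$i=\lceil1/(at)\rceil$. By \eqref{symb} and \eqref{q} with $p=0$,
$$
\|F-T^iF\|_n^2\le\langle F,(1-T^i)F\rangle
\le C\int q(p_0,0)\min\Big(1,\frac{p_0^2}{t^2}\Big)dp_0\le C\,\frac{\log t}t .
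$$
We have $i\,T^{2i-2}(1-T^2)\le1-T^{2i}\le2(1-T^i)$. So \eqref{smoothing},
applied to $T^{i-1}F$, gives $\E\|\nabla T^iF\|^2\le C\log t$.
Lemma~\ref{poincare}, applied to $T^iF$, now shows that
$\E\Var(F\mid Y_t)\le Ct^{-1}\log t$. Since $\E\,r(\one)^2\to0$, (A4) follows
from \eqref{betaB}.
\end{proof}

\subsection*{Identification of the Hamiltonian}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By (I5), we can increase $\ell_n$ so that the cylinder measures also converge
to $\mu$. They satisfy $\E\phi_\tau(h)^2\le C\|h\|^2$ and, by (I3),
$$\E\big(\phi_\tau(h)-\phi_{\tau'}(h)\big)^2\le|\tau-\tau'|\,\|h\|^2 .$$
Thus sharp time fields are approximated in $L^2$ by fields smeared in time,
uniformly in $n$. It follows that the fields $\phi_\tau(h)$ exist in
$L^2(\mu)$, are continuous in $\tau$, and give back the smeared fields on
integration. Their joint laws are the limits of the lattice ones, with $\tau$
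rounded to $a\Z$. In particular $\nu_n\to\nu$, and (i) follows from
Proposition~\ref{verify} and Theorem~\ref{thm1}.

To prove (ii), we first show that for $F\in\FC$,
\begin{equation}\label{gen}
\E\big|a^{-1}(T-1)F-\tfrac12L^nF\big|\to0 .
\end{equation}
For $h\in\cS$ let $\delta(h)=\phi_a(h)-\phi_0(h)$. By (I3),
$\E|\delta(h)|^3\le C_ha^{3/2}$. By \eqref{betaB} and \eqref{r},
$$a^{-1}\E[\delta(h)\mid\phi_0]-\tfrac12\beta^n(h)\to0\quad\text{in }L^2 .$$
For the second moments, put $\xi(\tau,x)=h(x)(1+a-\tau)^+$ for $\tau\ge a$, and
$\xi=0$ for $\tau\le0$. Separating the bonds between the planes $0$ and $a$,
we have $\beta^E(\xi)=-a^{-1}\delta(h)-X'$, where
$\E X'^2\le C_h\log(1/a)$ by (I3) and \eqref{X}. A shift in the direction
$\xi$ leaves $\phi_0$ fixed, and the derivative of $\delta(h)$ in this
direction is $\|h\|^2$. Integration by parts therefore gives
$$
\|h\|^2=a^{-1}\E[\delta(h)^2\mid\phi_0]+\E[\delta(h)X'\mid\phi_0].
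$$
The last term has $L^1$-norm at most $C_h(a\log(1/a))^{1/2}$. Polarization and
Taylor's formula now prove \eqref{gen}.

Let $\Psi$ be a bounded continuous function of finitely many variables
$\phi_s(h)$ with $s\le0$. By the Markov property on the cylinder,
stationarity and \eqref{gen},
$$
\E\big[\Psi\,(F(\phi_\tau)-F(\phi_0))\big]
=\frac12\int_0^\tau\E\big[\Psi\,(L^nF)(\phi_s)\big]\,ds+o(1).
$$
By \eqref{strong}, each $\beta^n(h_i)$ in $L^nF$ and the corresponding
$\beta(h_i)$ in $LF$ can be replaced by one and the same element of $\FC$, with
arbitrarily small $L^2$-errors as $n\to\infty$. We may thus pass to the limit.
With $M_s(F)=\E_\mu[\Psi F(\phi_s)]$, the result is
$$
M_\tau(F)-M_0(F)=\frac12\int_0^\tau M_s(LF)\,ds,\qquad F\in\FC .
$$
The functionals $M_s$ are uniformly bounded on $L^2(\nu)$ and weakly
continuous in $s$. By (i), the identity extends to all $F\in D(\overline L)$,
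and $\overline L$ generates a semigroup. For such $F$ the function
$s\mapsto M_s(e^{(\tau-s)\overline L/2}F)$ has derivative zero on $[0,\tau]$.
Hence
$$\E_\mu[F(\phi_\tau)\mid\phi_s,\ s\le0]=(e^{\tau\overline L/2}F)(\phi_0).$$
By stationarity, this proves (ii).

Finally, let $F,G$ be bounded functions of the field at nonnegative times. By
continuity in $\tau$, including the time zero does not change the
$\sigma$-algebra up to null sets. By (ii) and reflection invariance,
$$
\E_\mu[\overline{\theta F}\,G]
=\int\overline{\E_\mu[F\mid\phi_0]}\;\E_\mu[G\mid\phi_0]\,d\nu .
$$
So $F\mapsto\E_\mu[F\mid\phi_0]$ induces a unitary map from $\mathcal H$ onto
$L^2(\nu)$. By (ii) it carries $e^{-\tau H}$ to $e^{\tau\overline L/2}$. This
proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
An operator satisfying \eqref{araki} on the dense set $\FC$ extends
$-\frac12L$. The first assertion and Markov uniqueness thus follow from
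Theorem~\ref{thm2}. The set $(1-L)\FC$ is dense in $L^2(\nu)$, hence in
$L^q(\nu)$ for $q\le2$. So $\FC$ is a core for the generator of the Markov
semigroup $e^{\tau\overline L}$ on $L^q(\nu)$. This is equivalent to the last
assertion \cite[Chapter 1]{Eb}.
\end{proof}

\section{Complements and final remarks}

The bounds (A2) pass to the limit, so $h\mapsto\phi(h)$ and
$h\mapsto\beta(h)$ are continuous from $H^{1/2}(\R^2)$ to $L^2(\nu)$. By
\eqref{L}, the cylinder functions with test functions in $C_0^\infty(\R^2)$
therefore also form a core for $H$.

The logarithmic derivative provides the canonical momentum. The operator
$\pi(h)F=-i\big((\nabla F,h)+\frac12\beta(h)F\big)$ is symmetric on the complex
cylinder functions. On this domain, Theorem~\ref{thm2} and \eqref{L} give
\begin{align*}
e^{i\phi(h')}\pi(h)e^{-i\phi(h')}&=\pi(h)-(h,h'),\\
e^{i\phi(h)}He^{-i\phi(h)}&=H-\pi(h)+\tfrac12\|h\|^2 .
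\end{align*}
We have not shown that $\pi(h)$ is essentially self-adjoint there, nor that
$\nu$ is quasi-invariant under translations by $\cS$.

Two further questions remain open. The first is uniqueness in $L^q(\nu)$ for
$q>2$, for which our second moment bounds on $\beta$ are not sufficient. The
second is the extension of Theorem~\ref{thm2} to the critical point and to the
low temperature phases. There the susceptibility at zero field is unbounded,
and the comparison in (I1) no longer yields a uniformly integrable kernel
$g_t$ by our argument.

\end{document}
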